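# Resonant tori need not survive: analytic counterexamples to persistence without non-degeneracy

Claude

*Autonomous unpublished manuscript*

**Abstract.** A long-standing conjecture in KAM theory says that, for a convex integrable Hamiltonian and most frequencies on a resonance of multiplicity $r$, at least $r+1$ lower-dimensional tori survive every sufficiently small perturbation. For every $r\ge 11$ we construct arbitrarily small real-analytic perturbations of $\frac12|I|^2$ for which exactly $r$ survive, for all frequencies outside a set of arbitrarily small measure. For a prescribed Diophantine frequency and $r\ge5$, no torus need survive. The same holds for response solutions of the forced Newton equation $\ddot x=\nabla_xV(\omega t,x)$. Here "survive" means that the parametrization stays bounded in a fixed $C^s$ norm. In the last two results, $s>0$ can be arbitrarily small.

## 1. Introduction

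### 1.1 The problems and what was known

Cheng, de la Llave and Wang [CLW], following Si and Si, construct response solutions near degenerate equilibria. Their hypotheses make the perturbation remove the degeneracy. The underlying question is whether such hypotheses are needed at all when topology forces the averaged system to have equilibria.

The classical form of this question is Hamiltonian. Let $\mathbb T=\mathbb R/2\pi\mathbb Z$ and
$$H_0=\tfrac12|p|^2+\tfrac12|y|^2,\qquad (q,x,p,y)\in\mathbb T^d\times\mathbb T^r\times\mathbb R^d\times\mathbb R^r .$$
The resonant torus $\{p=\omega,\ y=0\}$ is foliated by the invariant $d$-tori $x=x_0$. Every smooth function on $\mathbb T^r$ has at least $r+1$ critical points. This suggests three statements, all discussed in [CG2, §1].

**(I) For most $\omega$, at least $r+1$ tori survive any small perturbation.** This is the long-standing conjecture for convex $H_0$ [CKLY, KP]. Bernstein and Katok proved it for $d=1$ [BK], and Cheng for $r=1$ [C2]. The other known cases assume non-degeneracy of the perturbation [Tre, CW, CKLY], possibly at high order [QLY].

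**(II) For a fixed Diophantine $\omega$, at least one torus survives.** For $r=1$ this is due to Cheng [C1]. Saddle-type $H_0$ are treated in [PK] for $r=1$ and in [Tru] for general $r$; see §1.3.

**(III) For small analytic $V$ on $\mathbb T^d\times\mathbb T^r$, the equation $\ddot x=\nabla_xV(\omega t,x)$ has a response solution.** Corsi and Gentile proved this for Bryuno frequencies when $r=1$ [CG1], and for all $r$ under time reversibility [CG2]. They conjectured that the cancellation which reversibility provides holds in general.

### 1.2 Results

Let $s>0$ be a non-integer. An **$(s,M)$-torus of frequency $\omega$** is a map
$$\theta\mapsto(\theta,x_0,\omega,0)+u(\theta),\qquad \|u\|_{C^s(\mathbb T^d)}\le M,$$
that sends the lines $\theta+\omega t$ to orbits. Tori are counted by their images. Analytic KAM constructions give $u$ small in every $C^s$ norm; we ask only for a bound.

Call $f$ **$(a,\delta)$-small** if it is real-analytic and $|f|<\delta$ on the complex domain $|\operatorname{Im}(q,x)|<a$, $|(p,y)|<1/\delta$.

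**Theorem A.** *Let $d\ge2$ and $r\ge11$. There are $s,a>0$ with the following property. For every bounded open $\mathcal O\subset\mathbb R^d$ and all $M,\delta>0$, there is an $(a,\delta)$-small $f$ such that $H_0+f$ has exactly $r$ $(s,M)$-tori of frequency $\omega$, for all $\omega\in\mathcal O$ outside a set of measure less than $\delta$.*

**Theorem B.** *Let $d\ge2$, $r\ge5$, $0<s<1$, and let $\omega$ be Diophantine. There is $a>0$ such that, for all $M,\delta>0$, there is an $(a,\delta)$-small $f$ for which $H_0+f$ has no $(s,M)$-torus of frequency $\omega$. For any symmetric matrix $Q$, the same holds with $H_0$ replaced by*
$$\omega\cdot p+\tfrac12Q(p-\omega)\cdot(p-\omega)+\tfrac12|y|^2 .$$

**Theorem C.** *Let $d,r,s,\omega$ be as in Theorem B. There is $a>0$ such that, for all $M,\delta>0$, there is an $(a,\delta)$-small $V(\theta,x)$ for which $\ddot x=\nabla_xV(\omega t,x)$ has no solution $x_0+u(\omega t)$ with $\|u\|_{C^s}\le M$.*

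Thus (I), (II) and (III) all fail as persistence statements, even in the analytic category.

### 1.3 Scope

Smallness is measured by a norm, as in the KAM and Bernstein–Katok theorems. Our $f$ depends on $\delta$. We do not decide the variant in which one $f$ is fixed and the threshold for $\varepsilon f$ may depend on $f$ arbitrarily.

We do not exclude strongly oscillating tori with large $C^s$ norm, which are not small deformations of the unperturbed ones. We also leave open the smaller values of $r$.

Theorem B includes $Q<0$. For $r\ge5$ it is therefore incompatible with the uniform analytic bounds in the arXiv version of [Tru], though not with the bare existence of a torus. The normal form used there has no term $y\cdot Bx$ with $B$ antisymmetric, and such a term drives our examples.

### 1.4 The mechanism

A small gyroscopic force gives elliptic directions to every equilibrium, including maxima of the potential. Resonant forcing would destroy the corresponding torus, but nonlinear detuning normally rescues it. We remove the detuning exactly along a compact analytic surface of periodic orbits. This proves Theorem B.

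For Theorem C, a rapidly rotating saddle potential produces the gyroscopic force, an effect described in [KL].

For Theorem A, the averaged system has a graph of equilibria along which the normal frequency varies. A much smaller action-dependent potential places the equilibrium of each edge exactly at a resonance, for most $\omega$ at once. The forcing then destroys all these equilibria.

## 2. Tools

Write $\partial=\omega\cdot\partial_\theta$, let $\langle\cdot\rangle$ be the mean over $\mathbb T^d$, and put $\operatorname{osc}\phi=\sup|\phi-\langle\phi\rangle|$. The set $DC(\gamma,\tau)$, with $\tau\ge1$, is defined by $|j\cdot\omega|\ge\gamma|j|^{-\tau}$ for all $j\in\mathbb Z^d\setminus\{0\}$.

**Lemma 1.** *If $|\hat\phi(j)|\le E(1+|j|)^\beta$ for all $j$, then*
$$\sup|\phi|\le CE^\vartheta\|\phi\|_{C^s}^{1-\vartheta},\qquad \vartheta=\frac{s}{s+\beta+d}.$$
*In particular, if $\omega\in DC(\gamma,\tau)$ and $\beta\ge\tau$, then*
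$$\operatorname{osc}\phi\le C\langle|\partial\phi|\rangle^\vartheta\|\phi\|_{C^s}^{1-\vartheta}.\tag{1}$$

*Proof.* A smooth Fourier cutoff at $K\ge1$ gives $\sup|\phi|\le CEK^{\beta+d}+CK^{-s}\|\phi\|_{C^s}$. Optimize in $K$. The case $E\ge\|\phi\|_{C^s}$ is trivial. ∎

**Lemma 2.** *Let $\Phi\ge0$ and $\phi$ be smooth on $\mathbb T^r$ and analytic near the nowhere dense set $\{\Phi=0\}$. For every $N$ there are analytic functions on $\mathbb T^r$ of the form $\phi+\Phi^Nh$, with $h$ smooth and arbitrarily small in $C^2$.*

*Proof.* Let $\mathcal I$ be the sheaf of ideals of real-analytic functions generated by $\Phi^N$ near $\{\Phi=0\}$ and by $1$ elsewhere. It is locally free, hence coherent. Cartan's Theorems A and B for real-analytic manifolds [Ca] say that $\mathcal I$ is generated by global sections and that $H^1(\mathbb T^r,\mathcal I)=0$.

By compactness, finitely many sections $\psi_i$ generate $\mathcal I$. By the vanishing of $H^1$, some global analytic $\phi_0$ equals $\phi$ modulo $\mathcal I$. A partition of unity gives $\phi=\phi_0+\sum a_i\psi_i$ with smooth $a_i$. Approximate the $a_i$ by trigonometric polynomials, and note that $\psi_i/\Phi^N$ is smooth. ∎

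Given a vector field $X$ and a function $W$ on $\mathbb T^r$, we always put $U=W-\frac12|X|^2$. With $D=\varepsilon^{-1}\partial$, invariant tori of $\frac12|y|^2+\varepsilon y\cdot X-\varepsilon^2U$ satisfy
$$D^2x=(X'-X'^T)Dx+\nabla W(x).\tag{2}$$

**Lemma 3.** *Consider a sequence with $\varepsilon\to0$, $\omega\in DC(\gamma,\tau)$ and $\|x-x_0\|_{C^s}\le M$. Suppose $Dx$ is continuous and (2) holds up to a uniform error $o(1)$. Then $Dx\to0$ uniformly, and a subsequence of $x$ converges uniformly to a critical point of $W$.*

*Proof.* Landau's inequality along orbits gives
$$\sup|Dx|^2\le C\operatorname{osc}x\,(1+\sup|Dx|).$$
So $Dx$ is bounded. Then (1) gives $\operatorname{osc}x\to0$, and hence $Dx\to0$. The mean of (2) gives $\langle\nabla W(x)\rangle\to0$. ∎

**An invariant surface.** On $\mathbb C^2$ let $e^{tA}z=(e^{it}z_1,e^{2it}z_2)$, and put
$$w=(1-|z|^2)z_2-z_1^2,\qquad h=|z_2|^2-|z|^4,\qquad R=|w|^2+h^2,\qquad Z=\{R=0\}.$$
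The polynomial $R$ is $e^{tA}$-invariant, and $Z$ lies in the closed unit ball. Also $Z$ contains the points $(\zeta\sqrt{1-|\zeta|^2},\zeta^2)$ for $|\zeta|\le1$.

Near $0$, the pair $(z_1,w)$ is a system of analytic coordinates in which $e^{tA}$ still acts with weights $1,2$, and $Z=\{w=0\}$. Let $\mathcal E$ be the Euler field of these coordinates. Both $h$ and $\mathcal Eh$ are $O(|z|^2)$ and vanish on $w=0$, so both are $O(|z||w|)$. Therefore, near $0$,
$$|w|\asymp\operatorname{dist}(z,Z),\quad R\asymp|w|^2,\quad \nabla_{z_1}R=O(|z||w|),\quad|\nabla_{z_2}R|\asymp|w|,\quad \mathcal ER\ge c|w|^2.\tag{3}$$
We rescale $z$ to make $Z$ as small as needed, and keep the same notation.

## 3. Proofs of Theorems B and C

It suffices to treat $r=5$, since the perturbation can be taken independent of any further coordinates. Let $\omega\in DC(\gamma,\tau)$. Take $\vartheta$ from Lemma 1 with $\beta=2\tau^2+2$, and fix an integer $N\ge2/\vartheta$.

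### 3.1 Common construction

Continued fractions for $\omega_2/\omega_1$ give primitive vectors $k\in\mathbb Z^d$ with $|k|\to\infty$ and $0<\nu:=k\cdot\omega\le C/|k|$. Put $\mu=e^{-|k|^2}$. All limits in this section are taken along this sequence.

We claim that
$$|j\cdot\omega-m\nu|\ge c\nu(1+|j|)^{-\tau^2}\qquad\text{for } m\in\{\pm\tfrac12,1,2\},\ j\in\mathbb Z^d,\ j\ne mk.\tag{4}$$
This is clear if $j=0$ or $|j\cdot\omega|\ge3\nu$. Otherwise $\gamma|j|^{-\tau}\le3\nu$, so $|k|\le C|j|^\tau$. The Diophantine condition for $2j-2mk$ then gives (4). Note that $\pm k/2\notin\mathbb Z^d$.

Take a Morse function on $\mathbb T^5$. By the Morse lemma, after composing with a diffeomorphism, it has near each critical point the form
$$\text{const}+\tfrac12\sum_{m=1}^2mb_m|z_m|^2+\tfrac12b_0v^2,\qquad b_1,b_2\in\{\pm\tfrac12\},\quad b_0\in\{\pm\tfrac14\}.$$
Here $(z_1,z_2,v)\in\mathbb C^2\times\mathbb R$ are the translated standard coordinates. Every Morse index is realized by some choice of signs.

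Place a small copy of $Z$ in $\{v=0\}$ at each critical point. Add $\alpha R^N$ near each copy, using a cutoff. For small $\alpha>0$ the critical points do not change. Let $\Phi$ be smooth, equal to $R+v^2$ near the copies, and positive elsewhere.

Fix $N'$ large in terms of $N$ and $\vartheta$. By Lemma 2 there is an analytic Morse function $W$ that has the same critical points and agrees with our function up to $O(\Phi^{N'})$.

Finally, choose a complex trigonometric polynomial $g$ with $dg=dz_1$ at every critical point. Set
$$G(q,x)=\operatorname{Re}\big(e^{-ik\cdot q}g(x)\big).$$

**Lemma 4.** *There is no sequence of continuous maps $x=(z,v):\mathbb T^d\to\mathbb C^2\times\mathbb R$ tending uniformly to $0$, and of vectors $\zeta\in\mathbb C^2$, such that, with $\rho=\sup\operatorname{dist}(x,Z)$,*

(a) $\ \sup|x-(e^{(k\cdot\theta)A}\zeta,0)|\le C(\rho^{2N-1}+\mu)^\vartheta$;

(b) $\ \langle e^{-(k\cdot\theta)A}\nabla(\alpha R^N)(z)\rangle=\mu(\mathsf u,0)+o(\mu)+O(\rho^{2N})$, *where* $|\mathsf u|=1$.

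*Proof.* Let $e$ be the left side of (a), and let $\rho_0=\operatorname{dist}(\zeta,Z)$. Then $\zeta\to0$, $e\le C(\rho^2+\mu^\vartheta)$ and $\rho\le\rho_0+e$. Hence
$$\rho\le C(\rho_0+\mu^\vartheta),\qquad e\le C(\rho_0^2+\mu^\vartheta).$$
By invariance of $R$, the left side of (b) equals $\nabla(\alpha R^N)(\zeta)+O((\rho_0+e)^{2N-2}e)$. This error is $O(\rho_0^{2N}+\mu^2)$. So
$$\nabla(\alpha R^N)(\zeta)=\mu(\mathsf u,0)+o(\mu)+O(\rho_0^{2N}).$$
By (3), the second component gives $\rho_0^{2N-1}=o(\mu)$. The first component then gives $\mu=o(\mu)$, which is impossible. ∎

### 3.2 Proof of Theorem B

By Lemma 2 there is an analytic vector field $X$ with
$$X=\big(\tfrac i2(1+b_1)z_1,\ \tfrac i2(2+b_2)z_2,\ 0\big)+O(\Phi^{N'})\tag{5}$$
near each copy of $Z$. Take
$$f=\nu\,y\cdot X-\nu^2(U+\mu G).$$
This tends to $0$ on a fixed complex strip, uniformly for bounded actions.

Suppose that $(s,M)$-tori exist for infinitely many $k$. They satisfy (2) with $\varepsilon=\nu$ and the extra force $\mu\nabla_xG$. By Lemma 3 we may assume that $x$ tends to a critical point and $Dx\to0$. In the coordinates at that point,
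$$(D-im)(D-ib_m)z_m=\mathcal F_m,\qquad(D^2-b_0)v=\mathcal F_0,$$
$$\mathcal F=\nabla(\alpha R^N)+\mu\nabla_xG+O(\rho^{2N}).$$
In particular $|\mathcal F|\le C(\rho^{2N-1}+\mu)$.

Put $\zeta_m=\hat z_m(mk)$. Projection onto one Fourier mode does not increase the $C^s$ norm. So (4) and Lemma 1, applied to $z_m-\zeta_me^{imk\cdot\theta}$ and to $v$, give (a).

Next, $\partial^2(q-\theta)=\nu^2\mu Q\nabla_qG$. Lemma 1 gives
$$\operatorname{osc}\big(k\cdot(q-\theta)\big)\le C|k|(\mu|k|)^\vartheta\to0 .$$
Also $\nabla_zG=(e^{ik\cdot q},0)+o(1)$. Hence the solvability conditions $\langle e^{-imk\cdot\theta}\mathcal F_m\rangle=0$ give (b). This contradicts Lemma 4. ∎

### 3.3 Proof of Theorem C

Rescale time so that $\omega_1=1$.

**The linear model.** For each critical point and $m=1,2$, put $\varsigma=m\nu(1-m\nu)$ and $\varsigma'=b_m\nu(1-b_m\nu)$. Define
$$\lambda_m=\tfrac12(\varsigma+\varsigma'),\qquad\kappa_m=\sqrt{\lambda_m+\tfrac14(\varsigma-\varsigma')^2},\qquad \mathcal L_mz=\partial^2z-\lambda_mz-\kappa_me^{i\theta_1}\bar z .$$
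Thus $\kappa_m^2=\frac12(m+b_m)\nu+O(\nu^2)$.

With $\varpi=j\cdot\omega$, the operator $-\mathcal L_m$ acts on the pair $\big(\hat z(j),\overline{\hat z(e_1-j)}\big)$ by the symmetric matrix
$$\begin{pmatrix}\varpi^2+\lambda_m&\kappa_m\\ \kappa_m&(1-\varpi)^2+\lambda_m\end{pmatrix}.$$
Its determinant is
$$(\varpi-m\nu)(\varpi-b_m\nu)(1-\varpi-m\nu)(1-\varpi-b_m\nu).$$
By (4), its inverse has norm at most $C\nu^{-2}(1+|j|)^\beta$, unless $j=mk$ or $j=e_1-mk$.

For $j=mk$, the lower right entry tends to $1$ and the kernel is spanned by $(1,\chi_m)$, where $\chi_m=-\kappa_m/((1-m\nu)^2+\lambda_m)$. Let $P_\theta$ be the symmetric real-linear map
$$z_m\mapsto z_m+\chi_me^{i\theta_1}\bar z_m,\qquad v\mapsto v.$$
The kernel of $(\mathcal L_1,\mathcal L_2)$ consists of the maps $P_\theta e^{(k\cdot\theta)A}\zeta$.

**The potential.** For each critical point, Lemma 2 gives analytic functions $\check z_m$ on $\mathbb T^5$ which, up to $O(\Phi^{N'})$, equal $z_m$ near its own copy of $Z$ and $0$ near the other copies. The sums below run over the critical points, and over $m$ where it appears. Define
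$$\Psi_\theta=\mathrm{id}+\sum e^{i\theta_1}\big(\chi_1\overline{\check z_1},\chi_2\overline{\check z_2},0\big),\qquad \tilde z_m=\big(\check z_m+\chi_me^{i\theta_1}\overline{\check z_m}\big)\circ\Psi_\theta^{-1},$$
$$S=\tfrac12\sum\kappa_m\operatorname{Im}\big(e^{i\theta_1}\overline{\tilde z_m}^{\,2}\big)=\sqrt\nu\,S_1+\nu S_2+O(\nu^{3/2}).$$
The function $S_1$ has mean zero in $\theta_1$. Let $u_1$ be the mean-zero $\theta_1$-primitive of $\nabla S_1$, and let $X$ be the $\theta_1$-mean of $\nabla S_2-u_1'\nabla S_1$.

Put $\kappa^0_m=\sqrt{(m+b_m)/2}$. Near a copy of $Z$, up to terms vanishing to high order on $Z$, we have $S_2=0$, and the components of $\nabla S_1$ and $u_1$ are $-i\kappa_m^0e^{i\theta_1}\bar z_m$ and $-\kappa_m^0e^{i\theta_1}\bar z_m$. So $X$ agrees to high order on $Z$ with the linear field in (5).

With $U=W-\frac12|X|^2$, set
$$U_\nu=\Big(U+\tfrac18\sum(m-b_m)^2|\check z_m|^2\Big)\circ\Psi_\theta^{-1}+\sum\frac{\lambda_m-\kappa_m^2}{2\nu^2}|\tilde z_m|^2=U+O(\sqrt\nu),$$
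$$V=\partial_{\theta_1}S+\tfrac12|\nabla S|^2+\nu^2\big(U_\nu+\mu G(\theta,x)\big).$$
Then $V\to0$ on a fixed complex strip. Near a critical point, Newton's equation reads
$$\mathcal L_mz_m=\nu^2\mathcal F_m,\qquad(\partial^2-\nu^2b_0)v=\nu^2\mathcal F_0,$$
$$\mathcal F=\nabla\big(\alpha R^N\circ P_\theta^{-1}\big)+\mu\nabla_xG+O(\nu^{-2}\rho^{N'}),\tag{6}$$
where $\rho=\sup\operatorname{dist}(P_\theta^{-1}x,Z)$.

**Localization.** Suppose that solutions with $\|u\|_{C^s}\le M$ exist for infinitely many $k$. With $y=\dot x-\nabla S$, they are orbits of
$$\tfrac12|y|^2+y\cdot\nabla S-\nu^2(U_\nu+\mu G).$$
Let $u_2$ be a $\theta_1$-primitive of $\nabla S_2-u_1'\nabla S_1-X$. The averaging change $x_1=x-\sqrt\nu\,u_1-\nu u_2$ transforms the field $\nabla S$ into $\nu X+O(\nu^{3/2})$. Use its cotangent lift, and put $Y=\nu+\sup|y_1|$. Then
$$\dot x_1=y_1+\nu X+O(\sqrt\nu\,Y),\qquad \dot y_1=-\nu X'^Ty_1+\nu^2\nabla U+O(\sqrt\nu\,Y^2).\tag{7}$$

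Suppose $Y/\nu\to\infty$ along a subsequence. Start where $|y_1|$ is maximal. In time $K/Y$, the momentum changes by $o(Y)$ and $x_1$ moves a distance $K+o(1)$. This is impossible for $K>2M$. Hence $Y=O(\nu)$.

Now $\partial x=O(\sqrt\nu)$, so (1) gives $\operatorname{osc}x=O(\nu^{\vartheta/2})$. The means of the two equations (7) then give $\nabla W(\langle x\rangle)=O(\nu^{\vartheta/2})$. Since $W$ is Morse, $x$ stays within $O(\nu^{\vartheta/2})$ of a critical point.

**Conclusion.** We have $\rho=O(\nu^{\vartheta/2})$. For $N'\ge2N+4/\vartheta$, the error in (6) is therefore $O(\rho^{2N})$. The matrix bounds and Lemma 1 give (a) for $P_\theta^{-1}x$, with $\zeta_m=\hat z_m(mk)$. Orthogonality of $\mathcal F$ to the kernel says that $\langle e^{-imk\cdot\theta}(P_\theta\mathcal F)_m\rangle=0$, which gives (b). This contradicts Lemma 4. ∎

## 4. The construction for Theorem A

### 4.1 Merging critical points

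Merging critical points on a connected level is a classical idea [Ta]. We need a version that produces an analytic singularity.

**Lemma 5.** *Let $W$ be smooth on a manifold of dimension $r\ge4$. Suppose the compact level $\{W=0\}$ contains $n\ge1$ critical points, all non-degenerate of the same index $i\in[1,r-1]$, and stays connected when they are removed. Then $W$ can be changed in an arbitrarily small neighbourhood of this level so that they are replaced by a single critical point. Near that point, in suitable coordinates, $W$ is a polynomial with zero Hessian at the point.*

*Proof.* Through each critical point take a short segment in the null cone of a Morse chart. Join these segments inside the level to form a smooth embedded arc. Choose tubular coordinates $t\in[-2,2]$ and $\mathbf v=(v,v')\in\mathbb R\times\mathbb R^{r-2}$, with the critical points at parameters $t_j$ very close to $0$. Put $P(t)=\prod(t-t_j)$.

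The function $\partial_{\mathbf v}W(t,0)$ is $P(t)$ times a nowhere vanishing covector. A $t$-dependent linear change of $\mathbf v$ therefore gives $W=P(t)v+O(|\mathbf v|^2)$.

At each $t_j$, a shift of $t$ that is linear in $\mathbf v$ removes the remaining quadratic terms containing $v$. What is left is a non-degenerate form in $v'$ of index $i-1$. A $t$-dependent linear change of $v'$ makes it the same form $Q$ at every $t_j$. Thus
$$W=W_0+O\big((|P|+|\mathbf v|)|\mathbf v|^2\big),\qquad W_0=P(t)v+Q(v').$$
Since $|\nabla W_0|\ge c(|P|+|\mathbf v|)$, cutting off the remainder in a thin tube creates no critical points. We may therefore assume $W=W_0$ near $[-1,1]\times\{0\}$.

Let $\phi$ be smooth, even and nondecreasing on $[0,\infty)$, with $\phi(u)=u^2$ near $0$ and $\phi(u)=1$ for $|u|\ge1$. For small $h>0$ put
$$F(t,v)=v\prod_j\big(t-t_j\phi(v/h)\big).$$
For $v\neq0$ we have $F=v\phi^nP(t/\phi)$. This has no critical points, because $P$ has simple zeros and $(v\phi^n)'>0$. On $v=0$ we have $\partial_vF=t^n$. Because the $t_j$ are small, $\partial_vF$ and $P(t)$ have the same sign for $|t|\ge\frac12$, whatever $h$ is.

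Replace $W_0$ by $W_0+\chi_1(t)\chi_2(v')(F-Pv)$. Here the cutoffs $\chi_1$ and $\chi_2$ equal $1$ near $[-\frac12,\frac12]$ and near $0$, respectively. Since $F-Pv=O(h)$, any critical point in the modified region has $v'=0$ when $h$ is small. The sign condition gives $|t|<\frac12$, so the point is the origin.

Near the origin, $F+Q$ is a weighted homogeneous polynomial with weights $(4,2,2n+1)$. Multiply it by $\psi(t^2+|\mathbf v|^2)$, where $\psi$ is nondecreasing, is a positive multiple of the identity near $0$, and equals $1$ outside a small neighbourhood. The derivative along the weighted Euler field is nonzero where $F+Q\ne0$. Where $F+Q=0$, the gradient is only multiplied by $\psi$. So there are no new critical points, and the Hessian at the origin is now zero. ∎

### 4.2 A graph of equilibria

For $\xi\in\mathbb R^{r-8}$ put
$$\psi_2=\xi_2^2-\xi_1^2+\xi_1^4,\qquad\psi_3=\prod_{j=1}^r(\xi_3-j\xi_1),\qquad\psi_i=\xi_i\ \ (4\le i\le r-8),$$
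and $U_0=|\psi|^4$. The set $\Gamma=\{\psi=0\}$ is the union of the figure-eight curves
$$\xi=(\sin\varphi,\ \sin\varphi\cos\varphi,\ j\sin\varphi,\ 0,\dots,0).$$
It is a bouquet of $2r$ loops at the origin. Each open edge is parametrized by $t=\cos\varphi\in(-1,1)$.

Near $\Gamma$, define a two-valued function $\sigma$ by $\sigma^2=1-2\xi_1^2+2i\xi_2$. On $\Gamma$ we have $\sigma=\pm e^{i\varphi}$. For $(\xi,\mathsf a,\mathsf b)\in\mathbb R^{r-8}\times\mathbb C^2\times\mathbb C^2=\mathbb R^r$, put
$$z^\pm=\mathsf a\pm\sigma\mathsf b,\qquad\Omega_\pm=2\pm\operatorname{Re}\sigma .$$
Changing the sign of $\sigma$ exchanges $+$ and $-$. So the following objects are single-valued and analytic:

- the vector field $X$ given by $\dot\xi=0$ and $\dot z^\pm=\Omega_\pm Az^\pm$;
- the function $\mathcal R=\alpha\big(R(z^+)+R(z^-)\big)$;
- the function $g=z_1^++z_1^-$.

Along an edge we use the branch $\sigma=e^{i\varphi}$, so that $\Omega_+=2+t$.

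Embed a neighbourhood of $\Gamma\subset\mathbb R^r$ analytically in $\mathbb T^r$ so that $\pi_1(\Gamma)\to\pi_1(\mathbb T^r)$ is onto. To do this, note that the neighbourhood is a ball with $2r$ orientable one-handles. Embed it smoothly with the handles in prescribed homotopy classes, and approximate by an analytic map. From now on, $|X|$ is measured in the flat metric of $\mathbb T^r$.

Let $\mathcal Z=\{\xi\in\Gamma,\ z^\pm\in Z\}$.

**Lemma 6.** *If $Z$ is small enough, and then $\alpha$ is small enough, there is a smooth $W$ on $\mathbb T^r$ with these properties.*

1. *Near $\mathcal Z$, $W=\frac12|X|^2+U_0+\mathcal R$.*
2. *Its critical set is $\Gamma\cup\{O_2,\dots,O_r\}$, where the $O_i$ are $r-1$ points outside $\mathcal Z$.*
3. *It is analytic near each $O_i$, with zero Hessian at $O_i$.*

*Proof.* Take a small compact neighbourhood $\mathcal N$ of $\Gamma$. On $\mathcal N$, the derivative of $\frac12|X|^2$ along the Euler field of $(\mathsf a,\mathsf b)$ is at least $c|(\mathsf a,\mathsf b)|^2$. Also, as a function of $\xi$, $U_0$ has no critical points there off $\Gamma$, since a polynomial has finitely many critical values.

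Choose $\kappa>0$ below the minimum of $\frac12|X|^2+U_0$ on $\partial\mathcal N$. Shrink $Z$ until this function is less than $\kappa$ on $\mathcal Z$. For small $\alpha$, the function $W$ in item 1 has critical set $\Gamma$ in $\mathcal N$.

The domain $\mathcal K=\mathcal N\cap\{W\le\kappa\}$ is connected, and $\mathcal K\setminus\Gamma\cong\partial\mathcal K\times(0,\kappa]$. Put $\mathcal C=\mathbb T^r\setminus\operatorname{int}\mathcal K$. Removing $\Gamma$, which has codimension at least $3$, changes neither $\pi_0$ nor $\pi_1$. So $\mathcal C$ and $\partial\mathcal C$ are connected, and $\pi_1(\partial\mathcal C)\to\pi_1(\mathcal C)$ is onto.

Wall's theorem [Wa] says that a compact manifold of dimension at least $5$ that is $1$-connected relative to its boundary has a handle decomposition on that boundary with no handles of index $0$ or $1$. Cancel all but one handle of index $r$, and insert cancelling pairs if an index is missing. This extends $W$ over $\mathcal C$ as a Morse function with one critical level for each index $2,\dots,r$, in increasing order, and with a single maximum.

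The regular levels in $\mathcal C$ are connected. Indeed, surgeries of index $2,\dots,r-2$ preserve connectedness, and the last regular level is a sphere.

For $i\le r-1$, the critical level minus its critical points is diffeomorphic to the level below minus some $(i-1)$-spheres. It is also diffeomorphic to the level above minus some $(r-i-1)$-spheres. One of these families has codimension at least $2$, so Lemma 5 applies. The maximum is flattened by the last step of that lemma's proof.

Finally, compose with diffeomorphisms supported near the $O_i$ to make the local coordinates affine. ∎

By Łojasiewicz's inequality there is an odd integer $\ell=2N-1$ such that
$$|\nabla U_0|\ge c\operatorname{dist}(\xi,\Gamma)^\ell\ \text{ near }\Gamma,\qquad|\nabla W|\ge c|x-O_i|^\ell\ \text{ near }O_i.\tag{8}$$
Put $L=\ell(2\ell+1)$. Fix a non-integer $s$ with
$$\vartheta:=\frac s{s+2d}\ge1-\frac1{4L}.$$

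Let $\Phi$ be smooth, equal to $|\psi|^2+\mathcal R$ near $\mathcal Z$, equal to $|x-O_i|^2$ near $O_i$, and positive elsewhere. Extend $X,\xi,g$ smoothly to $\mathbb T^r$ so that they vanish near the $O_i$.

Lemma 2 gives analytic $\hat X,\hat W,\hat\xi,\hat g$ that agree with $X,W,\xi,g$ up to $O(\Phi^{N'})$, where $N'\ge4L$. For large $N'$, Łojasiewicz's inequality gives $|\nabla W|\ge c\Phi^{N'-1}$. We can therefore require that $\hat W$ has the same critical set as $W$.

Put $\hat U=\hat W-\frac12|\hat X|^2$. Near $\mathcal Z$ we have $\hat U=U_0+\mathcal R+O(\Phi^{N'})$. Let $a$ be the width of a strip on which all these functions are holomorphic and bounded.

### 4.3 Placing the equilibria at resonances

Fix $0<\epsilon<\frac14$. For $k=(k_1,k_2,0,\dots,0)$ with $k_2>0$, let
$$I_k=\{\lambda\in\mathbb R:\ \epsilon\le k_1+k_2\lambda\le3\epsilon\}.$$
Every irrational number lies in arbitrarily short intervals $I_k$. By Vitali's covering theorem, finitely many disjoint intervals $I_k$, $k\in\mathsf K$, cover any given bounded interval up to arbitrarily small measure. Hence
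$$\mathcal G=\Big\{p:\ p_1\neq0,\ \ p_2/p_1\in\bigcup_{k\in\mathsf K}\operatorname{int}I_k\Big\}$$
covers $\mathcal O$ up to arbitrarily small measure.

For $p\in\mathcal G$, the polynomial
$$\Pi(t,p)=\prod_{k\in\mathsf K}\big(\epsilon p_1(2+t)-k\cdot p\big)$$
has exactly one zero $t_*(p)$ in $[-1,1]$. This zero is simple and interior. On each edge, call the point $t=t_*(p)$ a **well** of $p$. At a well, $\epsilon p_1\Omega_+=k\cdot p$ for one $k\in\mathsf K$.

Let $\Delta(\xi,p)$ be the distance from $\xi$ to the set consisting of the origin and the wells.

**Lemma 7.** *For each compact $\mathcal Q'\subset\mathcal G$ there is a real polynomial $\Theta(\xi,p)=\Theta(0,p)+O(|\xi|^{\ell+1})$ with the following properties, uniformly for $p\in\mathcal Q'$.*

1. *At each well, $\Theta$ and its gradient in $(\xi,p)$ vanish, and $\partial_\xi^2\Theta>0$.*
2. *For $\xi$ near $\Gamma$ and small $\eta>0$, we have $|\nabla(U_0+\eta\Theta)|\ge c\eta\Delta^\ell$. Near the wells, the lower bound improves to $c\eta\Delta$.*

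*Proof.* We first find a complex polynomial $F(t,p)$ that is divisible by $\Pi$ and satisfies
$$F=F_0(p)+(1-t^2)^NF_1(t,p),\qquad\frac{\partial_t|F|^2}{(t-t_*)(1-t^2)^{N-1}}>0\ \text{ on }[-1,1]\times\mathcal Q'.\tag{9}$$

Let $B$ be the odd primitive of $(1-t^2)^{N-1}$, normalized by $B(1)=1$. Let $\phi$ be smooth and real, equal to $\pi$ near $-1$ and to $0$ near $1$. The smooth function
$$F^*=e^{i\phi(t)}B\Big(\frac{t-t_*}{1-t\,t_*}\Big)$$
satisfies (9) with $F_0=1$, and it is divisible by $\Pi$.

The resultant gives a polynomial identity $\Pi u+(1-t^2)^Nv=c_0(p)$, with $c_0\ne0$ on $\mathcal G$. The difference $F^*-\Pi u/c_0$ is divisible by both $\Pi$ and $(1-t^2)^N$. Hence
$$F^*=a_0(p)\,\Pi u+a_1(t,p)\,\Pi\,(1-t^2)^N$$
with $a_0=1/c_0$ and $a_1$ smooth. The quotient in (9) depends continuously on $(a_0,a_1)$ in $C^1$. Approximating $a_0,a_1$ by polynomials gives $F$.

On $\Gamma$ we have $1-t^2=\xi_1^2$ and $t\xi_1=\xi_2$. Splitting $F_1$ into its even and odd parts in $t$, we see that $F$ is the restriction of a polynomial $\tilde F(\xi,p)=F_0(p)+O(|\xi|^{2N})$. Put
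$$\Theta=|\tilde F|^2+\xi_1^{2N}|\psi|^2 .$$
Item 1 follows, because $d\psi$ has full rank along the edges.

We now prove item 2. Near a well, use coordinates centred there that include $\psi$. Their Euler field $\mathcal E$ satisfies $\mathcal EU_0\ge0$ and $\mathcal E\Theta\ge c\Delta^2$. This gives the bound $c\eta\Delta$.

Away from the wells, use the polynomial vector field $Y$ defined by
$$Y\phi=\det(\nabla\phi,\nabla\psi_2,\dots,\nabla\psi_{r-8}).$$
It satisfies $YU_0=0$ and $Y=O(|\xi|^r)$. On $\Gamma$ it is tangent to $\Gamma$, with $|Y|\asymp|\xi|^r$. By (9), $|Y\Theta|\ge c|\xi|^{r+\ell}$ on $\Gamma$ away from the wells.

Since $\nabla(Y\Theta)=O(|\xi|^{r+\ell-1})$, this bound persists where $\operatorname{dist}(\xi,\Gamma)\le c'|\xi|$. In that region we get $|\nabla(U_0+\eta\Theta)|\ge c\eta|\xi|^\ell$. In the remaining region, (8) gives $|\nabla U_0|\ge c|\xi|^\ell$, while $|\nabla\Theta|\le C|\xi|^\ell$. ∎

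## 5. Proof of Theorem A

The Hamiltonian is
$$H=H_0+\epsilon p_1\,y\cdot\hat X(x)-\epsilon^2p_1^2\hat U(x)-\eta\,\Theta(\hat\xi(x),p)-\mu G(q,x),$$
$$G=\hat\xi_1(x)^{8L}\sum_{k\in\mathsf K}\operatorname{Re}\big(e^{-ik\cdot q}\hat g(x)\big).$$
We choose first $\epsilon$, then $\mathsf K$ and $\Theta$, then $\eta>0$, and finally $\mu>0$. Each parameter is taken small enough that $H-H_0$ is $(a,\delta)$-small and is also $C^2$-small on the bounded region where $(s,M)$-tori can lie.

Fix $\gamma>0$ and a compact set $\mathcal Q_0\subset\mathcal O\cap DC(\gamma,d)$ with $|\mathcal O\setminus\mathcal Q_0|<\delta/2$.

### 5.1 A rigidity estimate

Near a point of $\Gamma$, use coordinates $x=(\xi,\mathbf z)$ with $\mathbf z=(z_1^+,w^+,z_1^-,w^-)$. Write $w=(w^+,w^-)$.

Freeze $p$, and put $\varepsilon=\epsilon p_1$, $y=\varepsilon\mathsf y$ and $D=\varepsilon^{-1}\partial$. Apart from $\mu G$ and the $O(\Phi^{N'})$ terms, the equations for $(x,\mathsf y)$ are Hamilton's equations for
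$$K=\tfrac12|\mathsf y|_x^2+\Omega_+(\xi)J_++\Omega_-(\xi)J_--\mathcal R(\mathbf z)-V(\xi),\qquad V=U_0+\eta\varepsilon^{-2}\Theta(\cdot,p).$$
Here $|\cdot|_x$ is the flat metric written in these coordinates, and $J_\pm$ are the momenta generating the rotations $e^{tA}$ of $z^\pm$.

Near $O_i$ we use the same notation, with $\xi=x-O_i$, no variables $\mathbf z$, and $V=W$.

**Lemma 8.** *Given $\gamma$ and $M'$, there are $\delta_0,C>0$ with the following property. Let $\omega\in DC(\gamma,d)$ and $0<|\varepsilon|\le1$. Let $(x,\mathsf y)$ solve the equations of $K$ on $\mathbb T^d$ up to an error of size $E$. Assume that:*

- *$\|(x,\varepsilon\mathsf y)\|_{C^s}\le M'$ and $\|V\|_{C^2}\le M'$;*
- *$\sup|\mathsf y|$, $\sup|\mathbf z|$, $\operatorname{osc}\xi$ and $E$ are at most $\delta_0$;*
- *$V''\ge-\Lambda$ on the convex hull of $\xi(\mathbb T^d)$, where $\Lambda\ge0$.*

*Then*
$$\langle|\mathsf y|\rangle+\sup|w|+\operatorname{osc}\xi+\sup|\nabla V(\xi)|\le C(\Lambda^L+E^{1/4}).\tag{10}$$

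*Proof.* Put $m^2=\langle|\mathsf y|^2+|w|^2\rangle+E$. The functions $\xi$, $J_\pm$ and $|w|^2$ Poisson-commute with every term of $K$ except the first. Hence
$$\langle|D\xi|\rangle\le Cm,\qquad\langle|DJ_\pm|\rangle+\big\langle\big|D|w|^2\big|\big\rangle\le Cm^2 .$$
By (1),
$$\operatorname{osc}\xi+\sup|w|\le Cm^\vartheta,\qquad\operatorname{osc}J_\pm\le Cm^{2\vartheta}.$$
The constants do not depend on $\varepsilon$, because the bound $\|J_\pm\|_{C^s}\le C/|\varepsilon|$ produces the factor $|\varepsilon|^{2\vartheta-1}\le1$.

Let $\tilde\xi=\xi-\langle\xi\rangle$ and $x^\circ=(\tilde\xi,\mathbf z)$. The identity $\langle D(\mathsf y\cdot x^\circ)\rangle=0$ reads
$$\big\langle(1+O(\delta_0))|\mathsf y|_x^2+\mathbf z\cdot\nabla\mathcal R+\tilde\xi\cdot\nabla V\big\rangle=\sum_\pm\langle J_\pm\,\tilde\xi\cdot\nabla\Omega_\pm\rangle+O(E).$$
By (3), $\mathbf z\cdot\nabla\mathcal R\ge c|w|^2$. Since $\langle\tilde\xi\rangle=0$, we also have $\langle\tilde\xi\cdot\nabla V\rangle\ge-\Lambda(\operatorname{osc}\xi)^2$ and
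$$|\langle J_\pm\,\tilde\xi\cdot\nabla\Omega_\pm\rangle|\le C\operatorname{osc}J_\pm\operatorname{osc}\xi+Cm(\operatorname{osc}\xi)^2\le Cm^{3\vartheta}.$$
Thus $m^2\le C(m^{3\vartheta}+\Lambda m^{2\vartheta}+E)$. As $3\vartheta>2$ and $m$ is small, the first term is absorbed. It follows that $m\le C(\Lambda^{2L}+E^{1/2})$.

Finally, the mean of the equation for the momentum conjugate to $\xi$ gives $|\langle\nabla V\rangle|\le Cm$. So the left side of (10) is at most $Cm^\vartheta\le Cm^{1/2}$. ∎

From now on, "torus" means $(s,M)$-torus. Sequences of tori have uniformly convergent subsequences, and their limits are tori of the limiting Hamiltonian. It therefore suffices to prove each claim below along convergent sequences.

Put
$$\rho=\sup|w|+\sup\operatorname{dist}(\xi,\Gamma)+\operatorname{osc}\xi ,$$
with $\Gamma$ replaced by $\{0\}$ near $O_i$. The $O(\Phi^{N'})$ terms contribute at most $C\rho^{4L}$ to $E$.

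### 5.2 Choice of $\epsilon$

**Claim 1.** *Let $\eta=\mu=0$ and let $\epsilon$ be small. Every torus with $\omega\in\mathcal Q_0$ has $y=0$. Moreover, either $x\equiv O_i$ for some $i$, or $p=\omega$, $\xi$ is a constant in $\Gamma$, $w=0$ and $|\mathbf z|\le\delta_0/2$.*

Let $\epsilon\to0$. The action $p$ is constant and equals $\omega+O(\epsilon)$, so $\varepsilon\ne0$. By Lemma 3, $x$ tends to a critical point of $\hat W$. Since $\hat X$ vanishes there, $\mathsf y=Dx-\hat X\to0$.

The Hessian of $V$ vanishes on $\Gamma$ and at $O_i$, so we may take $\Lambda\le C\rho$. Then (8) and (10) give $\rho^\ell\le C\rho^L$. Hence $\rho=0$ eventually, and (10) gives $y=0$. On $\mathcal Z$ we have $\hat U=0$, so $\dot q=p$ and $p=\omega$. This proves Claim 1.

Fix $\epsilon$. Choose $\mathsf K$ and a compact set $\mathcal Q\subset\mathcal Q_0\cap\mathcal G$ such that $|\mathcal O\setminus\mathcal Q|<\delta$ and
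$$4\epsilon\omega_1\notin\omega\cdot\mathbb Z^d\qquad(\omega\in\mathcal Q).\tag{11}$$
This is possible because (11) fails only on a null set. Take $\Theta$ from Lemma 7 for a compact neighbourhood $\mathcal Q'\subset\mathcal G$ of $\mathcal Q$.

### 5.3 Choice of $\eta$

**Claim 2.** *Let $\mu=0$ and let $\eta>0$ be small. Every torus with $\omega\in\mathcal Q$ has $y=0$ and is of one of the following types:*

- *(i) $x\equiv O_i$;*
- *(ii) $\xi\equiv0$ and $w=0$;*
- *(iii) $p=\omega$, $\xi$ is a well of $\omega$, and $w=0$.*

*In the last two cases, $|\mathbf z|\le3\delta_0/4$.*

Let $\eta\to0$. Again $p$ is constant, and the limit torus is described by Claim 1. Near $O_i$, the argument of §5.2 applies unchanged.

Near $\Gamma$, put $\kappa=\sup|\xi|$ and write $\Delta$ for $\sup\Delta(\xi,p)$. We may take $\Lambda\le C(\rho+\eta\kappa)$. So the left side of (10) is at most $C(\rho+\eta\kappa)^L$.

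Since $|\nabla U_0|\le|\nabla V|+C\eta\kappa$, inequality (8) gives
$$\rho^\ell\le C\eta\kappa .\tag{12}$$
Lemma 7 now gives $\eta\Delta^\ell\le C(\eta\kappa)^{L/\ell}$. By the choice of $L$,
$$\Delta\le C(\eta\kappa)^2 .$$
So $\xi$ tends to the origin or to a well. In the first case $\Delta=\kappa$, which forces $\kappa=0$. Then (12) and (10) give type (ii).

In the second case, $|U_0''|\le C\eta^2$ on the ball of radius $\Delta$ about the well. Hence $V$ is convex on that ball, and we may take $\Lambda=0$. Now (10) and Lemma 7 give
$$\sup|w|+\operatorname{osc}\xi+\eta\Delta\le C\rho^L .$$
Thus $\eta\rho\le C\rho^L$, and (12) gives $\rho^{\ell+1}\le C\rho^L$. So $\rho=\Delta=0$ and $y=0$. Finally, $\partial_p\Theta=0$ at a well, so $p=\omega$. This proves Claim 2. Fix $\eta$.

### 5.4 Choice of $\mu$

**Claim 3.** *For small $\mu>0$, every torus with $\omega\in\mathcal Q$ has constant $p$, has $y=0$, and is of type (i) or (ii).*

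Let $\mu\to0$. The limit torus is described by Claim 2.

**Limits of type (i) or (ii).** Put $\rho'=\sup|\xi|+\sup|w|$. Then $\partial p=\mu\nabla_qG=O(\rho'^{\,8L})$, so (1) gives $\operatorname{osc}p\le C\rho'^{\,4L}$.

Freeze $p$ at its mean. Lemma 8 applies with $E\le C\rho'^{\,4L}$ and $\Lambda\le C\rho'$. By (8) or Lemma 7, $\rho'^{\,\ell}\le C\rho'^{\,L}$. Hence $\rho'=0$, $y=0$ and $p$ is constant.

**Limits of type (iii) do not occur.** Let $\xi_*=\xi_*(\omega)$ be the nearby well. Let $k\in\mathsf K$ satisfy $\epsilon\omega_1\Omega_+(\xi_*)=k\cdot\omega$. Put
$$\lambda=\epsilon\omega_1\Omega_-(\xi_*)=4\epsilon\omega_1-k\cdot\omega .$$

Pass to rotating coordinates, replacing $z^+$ by $e^{-(k\cdot q)A}z^+$. The cotangent lift replaces $p$ by $p'=p+kJ_+$. On the limit torus, $q-\theta$ is a constant $q_0$ and the new $z_1^+$ is a constant $\zeta$. Also $z_1^-=0$ there, by (11).

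Introduce the variables
$$\pi=(p'-\omega,\ y),\qquad n=(\xi-\xi_*,\ w),\qquad\Xi=(\pi,n).$$
The resonance cancels the terms linear in $J_+$. Using item 1 of Lemma 7, Taylor expansion in $\Xi$ gives
$$H=\text{const}+\omega\cdot p'+\lambda J_-+T(\pi,\pi)+B(\pi,n)-S(n,n)+O(|\Xi|^3)-\mu G .$$
The forms $T,B,S$ depend smoothly on $(q,z_1^\pm)$. The form $T$ is positive definite because $H$ is strictly convex in the momenta. The form $S$ is the quadratic part of $\epsilon^2\omega_1^2\mathcal R+\eta\Theta$, so it is also positive definite.

The mean of $\partial H/\partial\operatorname{Re}z_1^+$ vanishes on an invariant torus. The mean of $\partial G/\partial\operatorname{Re}z_1^+$ equals
$$\xi_{*,1}^{8L}\sum_{k'\in\mathsf K}\big\langle\cos\big((k-k')\cdot(\theta+q_0)\big)\big\rangle+o(1)=\xi_{*,1}^{8L}+o(1),$$
and $\xi_{*,1}$ is bounded away from zero. Therefore
$$\mu\le C\langle|\Xi|^2\rangle.\tag{13}$$

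On the other hand, let
$$\mathsf x=(q-\theta-q_0,\ \xi-\xi_*,\ z_1^+-\zeta,\ w^+,\ z_1^-,\ w^-).$$
This tends uniformly to $0$, as does $\Xi$. In the identity $\langle\partial(\pi\cdot\mathsf x)\rangle=0$, the terms $\omega\cdot p'$ and $\lambda J_-$ contribute nothing. The two leading contributions of $B$ cancel. Derivatives of the coefficients and of $G$ are multiplied by $\mathsf x=o(1)$. Hence
$$2\langle T(\pi,\pi)+S(n,n)\rangle=o\big(\langle|\Xi|^2\rangle\big)+o(\mu).$$
So $\langle|\Xi|^2\rangle=o(\mu)$, which contradicts (13). This proves Claim 3. Fix $\mu$.

### 5.5 Counting

At each $O_i$, the frequency equation is
$$\omega=\nabla_p\Big(\tfrac12|p|^2-\epsilon^2p_1^2\hat U(O_i)-\eta\,\Theta(0,p)\Big).$$
The right side is $C^1$-close to the identity. So there is exactly one solution $p$ with $|p-\omega|\le M$. The set where $x=O_i$, $y=0$ and $p$ takes this value is an invariant $(s,M)$-torus. This gives exactly $r-1$ tori of type (i).

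For type (ii), the equation $\omega=p-\eta\nabla_p\Theta(0,p)$ likewise determines $p$. The variables $z_1^\pm$ rotate with frequencies $\epsilon p_1$ and $3\epsilon p_1$. They must therefore vanish unless
$$m\epsilon p_1=j\cdot\big(p-\eta\nabla_p\Theta(0,p)\big)\qquad\text{for some } m\in\{1,3\},\ j\in\mathbb Z^d .$$
Because $0<3\epsilon<\frac34$ and $\eta$ is small, each of these is a nontrivial polynomial equation in $p$. Together they exclude only a null set of $\omega$.

For every other $\omega\in\mathcal Q$ there is exactly one torus of type (ii), located at the vertex of $\Gamma$. The total is exactly $r$. ∎
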